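\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title{Control of eigenfunctions for the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we return to a question studied by Burq--Zworski \cite{BZ1,BZ2} and Marzuola \cite{Ma}: which open sets must carry a fixed share of every eigenfunction of a partially rectangular billiard? We treat the Bunimovich stadium, using the hyperbolicity of its flow.

By a stadium we mean the domain $\Omega$ obtained from a rectangle $\Omega_0=[0,L]\times[-1,1]$ by attaching a half disc to each vertical side. We call the half discs \emph{caps}, the vertical sides \emph{mouths}, and the four corners of $\Omega_0$ \emph{junctions}.

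We show that for \emph{every} $L>0$ and every neighbourhood $V$ of the junctions, however small, all Dirichlet eigenfunctions satisfy
\begin{equation}\label{intro}
\int_V|u|^2\ge c\int_\Omega|u|^2 ,
\end{equation}
with $c>0$ independent of the eigenvalue (Theorem \ref{t:control}). In particular, no sequence of eigenfunctions concentrates on a periodic orbit that avoids the junctions. The scars which Heller \cite{He} discovered in this billiard are thus never complete on such orbits. We deduce \eqref{intro} from a trichotomy (Theorem \ref{t:main}). A semiclassical measure has full support, or is carried by the bouncing ball orbits, or gives positive mass to the boundary or to a periodic orbit through a junction. We are not able to remove the last alternative.

The control regions of \cite{BZ1,BZ2} meet every trajectory other than the bouncing balls. In \cite{Ma} a Sinai billiard is controlled from a neighbourhood of the whole obstacle, and in \cite{HHM} a polygon is controlled from its vertices. In all these results the uncontrolled trajectories are periodic and neutral. In \eqref{intro} they include a hyperbolic set of positive entropy. For closed negatively curved surfaces, Anantharaman \cite{An} excluded concentration on a closed geodesic. Full support was proved there by Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN}, using the fractal uncertainty principle of \cite{BD}; see \cite{Va} for open systems. These arguments need a smooth flow for times of order $\log(1/h)$, during which even a vanishing mass near a singularity matters. For results in the opposite direction, which produce exceptional eigenfunctions for almost every value of a parameter, see \cite{Ha,LL,LZ}.

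We keep the idea of \cite{DJ} of playing gaps in the stable direction against gaps in the unstable one, but we use neither the fractal uncertainty principle nor a long time calculus. We realize the phase space density of $u$ as the law of a stationary random trajectory with errors of size $h^{1/2}$. If the limit measure misses an open set, this forces gaps at scale $h^{1/2}$. Magnifying $u$ around a random point then gives a nonzero distribution which violates Beurling's gap theorem. The magnification is modelled on tangent measures \cite{Pr}, the coupling on \cite{Aa}, and the counting on the mass transport principle \cite[Chapter 8]{LP}.

The main obstacle comes from trajectories which creep along a cap. At angle $\theta$ they expand by $\theta^{-2}$ in bounded time, and on half of the scales involved they produce no gap. Proposition \ref{p:balance} shows that the two directions of time together lose no more scales than these trajectories supply.

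Below, $c,C>0$ are constants independent of $h$ which may change from line to line, and $\asymp$ means comparable up to such constants. A quantity of size $O(h^c)$ is called \emph{negligible}. Sums over the scales $R$ and $B$ run over powers of $2$.

\section{Wave packets on the line}

Let $\gamma(t)=\pi^{-1/4}e^{-t^2/2}$. For $z=(x,\zeta)\in\R^2$ put
\[
\tau_z\phi(t)=e^{i\zeta(t-x)}\phi(t-x),\qquad Tf(z)=(2\pi)^{-1/2}\langle f,\tau_z\gamma\rangle .
\]
Then $T$ is an isometry from $L^2(\R)$ into $L^2(\R^2)$. It remains one for periodic, or odd periodic, functions if both norms are taken over fundamental domains. In that case we regard $|Tf|^2dz$ as a measure on the quotient and make local computations in the plane. The inversion formula gives
\begin{equation}\label{inv}
|\langle f,\tau_z\phi\rangle|\le\int|Tf(z+a)|\,|T\phi(a)|\,da .
\end{equation}

We always choose units in which a wave packet has size one. Let $U$ be a unitary Fourier integral operator with semiclassical parameter $\hbar$ and canonical transformation $F$ (see \cite[Chapter 11]{Zw}). In these units, for $\phi$ in a bounded subset of $\mathcal S(\R)$,
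\begin{equation}\label{packet}
U\tau_z\phi=e^{i\beta(z)}\tau_{Fz}\big(M_z\phi+O_{\mathcal S}(\hbar^{1/2})\big),
\end{equation}
where $\beta$ is real and $M_z$ is a metaplectic operator for $DF(z)$. In particular the kernel of $TUT^*$ is $O(\langle z'-Fz\rangle^{-\infty})$.

\begin{prop}\label{p:couple}
Let $T_1,T_2$ be isometries from a Hilbert space into $L^2(X_1)$ and $L^2(X_2)$, and let $T_2T_1^*$ have a bounded kernel $k$. For every $f$ there is a measure on $X_1\times X_2$ with marginals $\mu_i=|T_if|^2$ and with density at most $2|T_1f(z)|\,|k(z',z)|\,|T_2f(z')|$.
\end{prop}
\begin{proof}
By \cite[Theorem 6]{St}, there is a measure with marginals $\mu_i$ below a given measure $\pi$ if and only if
$\mu_1(D_1)+\mu_2(D_2)\le\|f\|^2+\pi(D_1\times D_2)$ for all Borel sets $D_i$. Put $f_i=T_i^*1_{D_i}T_if$. Then $\|f_i\|^2\le\mu_i(D_i)=\langle f,f_i\rangle$. Expanding $0\le\|f-f_1-f_2\|^2$ gives $\mu_1(D_1)+\mu_2(D_2)\le\|f\|^2+2|\langle f_1,f_2\rangle|$, which suffices.
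\end{proof}

\begin{prop}\label{p:beurling}
Let $v\in\mathcal S'(\R)$, $\sigma>0$ and $R_i\to\infty$. Suppose that $v$ vanishes on intervals $I_i\subset[-R_i,R_i]$ of length at least $\sigma R_i$, and that $\hat v$ vanishes on some interval. Then $v=0$.
\end{prop}
\begin{proof}
Beurling's gap theorem \cite[Section VII.A]{Ko} states the following. If a finite complex measure vanishes on disjoint intervals $(a_i,b_i)\subset(0,\infty)$ with $a_i\to\infty$ and $\sum(b_i/a_i-1)^2=\infty$, and its Fourier transform vanishes on an interval, then it is zero. Let $\chi\in C_c^\infty$ have integral one, and put $\chi_\eps=\eps^{-1}\chi(\cdot/\eps)$. After shrinking the $I_i$, passing to a subsequence and possibly reflecting, the theorem applies to the Schwartz function $\hat\chi_\eps\cdot(v*\chi_\eps)$ for small $\eps$. Now let $\eps\to0$.
\end{proof}

\section{The stadium billiard}\label{s:stadium}

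Let $u=u_h\in H^2\cap H^1_0(\Omega)$ satisfy
\begin{equation}\label{quasi}
\|u\|=1,\qquad \|(h^2\Delta+1)u\|=O(h^2)
\end{equation}
along a sequence $h\to0$, from which we extract subsequences freely. Suppose that $u$, extended by zero, has the semiclassical measure $\mu$, a probability measure on $\overline\Omega\times S^1$. By \cite{GL}, the part of $\mu$ over $\Omega$ is invariant under the billiard flow, and $h\partial_nu$ is bounded in $L^2(\partial\Omega)$. Until Theorem \ref{t:main} we assume:
\begin{itemize}
\item[(H)] $\mu$ gives no mass to $\partial\Omega\times S^1$, nor to any non-vertical periodic orbit through a junction.
\end{itemize}

\subsection*{Flights and passages}
Apart from the bouncing balls, a trajectory alternates \emph{flights} across $\Omega_0$ and \emph{passages} through a cap. A line crossing a mouth at height $y$, at an angle $\alpha$ with the horizontal, has coordinates $(y,\eta)$ with $\eta=\sin\alpha$. We put $w=1/\cos\alpha$. Let $p$ be its angular momentum about the centre of the cap, and write $|p|=\cos\theta$. Then $|\alpha|\le\theta$, with equality exactly for lines through a junction.

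A passage preserves $p$, changes $w$ by a bounded factor, and consists of $n$ reflections, each of which turns the line by $2\theta$. In the coordinate $\xi=\alpha/2\theta\in\R/\mathbb Z$ it is the rotation by $\pm\pi/2\theta$.

We describe a tangent vector to the space of lines by its Jacobi data $(Y,Y')=(-\delta p,\delta\alpha)$. Up to sign, a passage and a flight act by
\begin{equation}\label{jacobi}
(Y,Y')\mapsto(Y,Y'+bY),\qquad (Y,Y')\mapsto(Y+tY',Y').
\end{equation}
Here $b=2n/\sin\theta\asymp\theta^{-2}$, and $t=L\cos\alpha+2l|\sin\alpha|\asymp w$, where $l$ is the number of reflections on the flat sides. Vectors with $YY'\ge0$ are called \emph{unstable}.

Images of unstable vectors are uniformly transversal to the curves of lines through a junction. Indeed, at the exit from a cap the displacement at the junction is $Y\pm Y'\sin\theta$, and $|Y'|\sin\theta\ge2|Y|$. At the entrance it is $Y+t'Y'$ in terms of the data before the flight, with $t'\asymp w$. After a flight they are also transversal to the curves $p=\mathrm{const}$.

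Let $\mu_0$ be the invariant flux measure which $\mu$ induces on the mouths. The curve of lines through a junction becomes unstable after a passage and a flight, so only countably many of these lines meet a junction again later. By Poincar\'e recurrence and (H), $\mu_0$ gives them no mass.

\subsection*{Traces and modes}
Extend $u$ from $\Omega_0$ by odd reflections in the flat sides, and let $\mathsf C=(1-h^2D_y^2)^{1/2}$. The incoming and outgoing \emph{traces} on a mouth are the odd periodic functions
\[
f=\tfrac12\big(\mathsf C^{1/2}u\pm\mathsf C^{-1/2}hD_xu\big),
\]
cut off smoothly to $\mathsf C\ge h^{c}$ with $c$ small. Separation of variables gives $\langle\mathsf C^{-1}f,f\rangle\le C$. It also shows that a flight acts on traces by $e^{iL\mathsf C/h}$, up to a negligible error. The traces have semiclassical measure $\mu_0$.

In a cap use polar coordinates $(r,\vartheta)$, $0\le\vartheta\le\pi$, oriented in either sense. We also separate variables there. For $h\nu=\cos\theta\ge1/2$, Debye's expansion \cite{Ol} gives the phase of $H^{(1)}_\nu(1/h)$ as
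\[
\Theta(\nu)=h^{-1}(\sin\theta-\theta\cos\theta)-\pi/4+O(h\theta^{-3}),
\]
and the expansion may be differentiated. Define $\nu_j$ by $\Theta(\nu_j)=\pi(j-\frac12)$. The functions $J_{\nu_j}(r/h)$ are Dirichlet eigenfunctions of $Q=r^2+h^2(r\partial_r)^2$ on $L^2((0,1),dr/r)$, with eigenvalues $(h\nu_j)^2$. By the Wronskian identity their squared norms are $|\Theta'(\nu_j)|/\pi\nu_j$. Let $\Phi_j$ be the normalized functions, and put
\[
c_j(\vartheta)=\tfrac12\big((h\nu_j)^{1/2}+(h\nu_j)^{-1/2}hD_\vartheta\big)\langle u(\cdot,\vartheta),\Phi_j\rangle .
\]
Then $\|c\|_{\ell^2}\le C$ and $c_j(\pi)=e^{i\pi\nu_j}c_j(0)+O_{\ell^2}(h)$. The incoming and outgoing \emph{mode functions} are $\sum c_j(\vartheta)e^{-2\pi ij\xi}$ for $\vartheta=0$ and $\vartheta=\pi$.

\subsection*{Levels}
We now cut the passages with small $\theta$ into steps of bounded expansion. Fix a large integer $k_0$, and let $k_1$ be the largest integer with $16^{k_1}\le h^{-1/2}$. Choose $\theta_k\in[4^{-k},2\cdot4^{-k}]$. A line is \emph{ordinary} if $\theta>\theta_{k_0}$, of \emph{class} $k$ if $\theta_{k+1}<\theta\le\theta_k$ with $k_0\le k\le k_1$, and in the \emph{core} if $\theta\le\theta_{k_1+1}$.

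A \emph{level} is a trace or a mode function $f$ written in some unit of length $\lambda$, that is, the function $\lambda^{1/2}f(\lambda\,\cdot)$. A line of class $k$ goes through four \emph{runs} of levels:
\begin{enumerate}
\item the incoming trace, in the units $2^{-i}h^{1/2}$, $i=0,\dots,k$;
\item the incoming mode function, in the units $4^k2^ih^{1/2}$, $i=k,\dots,2k$;
\item the outgoing mode function, in the same units, $i=2k,\dots,k$;
\item the outgoing trace, in the units $2^{-i}h^{1/2}$, $i=k,\dots,0$.
\end{enumerate}
The steps within a run are \emph{rescalings}. The three steps between runs are called the \emph{entry gate}, the \emph{twist} and the \emph{exit gate}. An ordinary line goes in a single step from the incoming to the outgoing trace, both with $i=0$. A line of the core has only the runs (1) and (4), with $k=k_1$, and they are not connected to each other. A flight leads from the outgoing trace on one mouth to the incoming trace on the other, both with $i=0$.

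A \emph{state} is a line together with one of its levels. Let $X$ be the set of states and $F$ the map which makes one step. It preserves area and is undefined at the end of the run (1) of the core. A \emph{branch} is the domain of one of the steps listed, ordinary passages being sorted by $n$. Let $\mu_h$ be the measure on $X$ which equals $|Tf|^2dz$ on the level $f$.

By averaging over the $\theta_k$, we may choose them so that, for all $s>0$, the set $\{\min_k|\theta/\theta_k-1|\le s\}$ has measure $O(s^{1/2})$ on the levels $i=0$, and $O(s^{1/2}\log^2(1/h))$ on all levels together.

We measure tangent vectors, and short distances, in the norm
\begin{equation}\label{norm}
|v|=h^{-1/2}\big(2^i|Y|+2^{-i}|Y'|\big).
\end{equation}
It is comparable to the Euclidean norm of the level, up to a power of $w$. For mode levels this follows from $|\delta j|\asymp\theta|Y|/h$, $\delta\xi=Y'/2\theta+O(\theta^{-2}Y)$ and $i\ge k$. In this norm gates and twists have bounded derivatives.

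For $z\in X$ put $z_n=F^nz$. Let $e$ be the unit tangent vector at $z$ to a beam which entered the current cap with $Y'=0$, and let $\Lambda_n=|DF^n(z)e|$.

\begin{prop}\label{p:hyp}
There are $c_0,C_0>0$, depending only on $L$, with the following property. Define the weight of a state by $\omega=c_0$ if $i=0$, $\omega=1$ if $i\ge C_0$, and $\omega=0$ otherwise. Then for $0\le j\le n$,
\[
\|DF^{n-j}(z_j)\|\asymp\Lambda_n/\Lambda_j\ge c\,2^{\omega(z_j)+\dots+\omega(z_{n-1})}.
\]
\end{prop}
\begin{proof}
The matrices in \eqref{jacobi} have nonnegative entries. The image of $e$ has $|Y'|\le C|Y|$ when it enters a cap, and $|Y'|\asymp b|Y|$ when it leaves. So \eqref{norm} shows that the images of any unit vector at $z_j$ are bounded by a constant times those of the normalized image of $e$. It also shows that, within a passage, $\Lambda$ is comparable to $2$ raised to the number of rescalings made. A passage followed by a flight multiplies $|Y|$ by at least $1+tb$. This is at least $1+c$, and for class $k$ at least $c16^k$, whereas the total weight is $2c_0$, respectively $4k+4-2C_0+2c_0$.
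\end{proof}

We take $k_0>C_0$. A \emph{checkpoint} is a state whose next step is not a rescaling; this includes the end of the run (1) of the core. We name a checkpoint after its step. Define $d(z)$ at a checkpoint to be the minimum of $h^{-1/2}w^{-A}$, where $A$ is a large constant, and of the following quantity:
\begin{itemize}
\item at an ordinary passage, an entry gate or the end of the core, the distance to the lines which enter through a junction or have $\theta=\theta_k$ for some $k$, and, for ordinary passages, to those which leave through a junction;
\item at a twist, the length of the circle $\{\xi\in\R/\mathbb Z\}$, which is $\asymp16^{-k}h^{-1/2}\ge c$;
\item at an exit gate, the distance to the lines which leave through a junction;
\item at a flight, $\infty$. (A flight is smooth after unfolding the flat sides.)
\end{itemize}
At the gates of class $k$, and at the end of the core with $k=k_1$, we have $d\le C8^{-k}h^{-1/2}$. On the ball of radius $d(z)/2$ the step is smooth, and
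\begin{equation}\label{second}
\|DF(z')-DF(z)\|\le C\|DF(z)\|\,|z'-z|/d(z).
\end{equation}

We record two bounds on masses.
\begin{itemize}
\item[(M1)] We have $\mu_h(X)=O(\log(1/h))$, and $\int_{i=0}w\,d\mu_h\le C$. The states within $n$ steps of an end of a run have measure $O(n)$.
\item[(M2)] For each $n$, the measure of the states within $n$ steps of a checkpoint with $h^{1/2}d\le\delta$ tends to $0$ as $h\to0$ and then $\delta\to0$.
\end{itemize}
For (M1), each level has bounded mass, and different classes are almost orthogonal, being separated in the calculus with parameter $h\theta^{-3}$. For (M2), the classes $k\ge k'$ contribute $O(n)$ times the flux along the flat sides and the arcs within angle $C4^{-k'}$ of the boundary. By (H) this tends to $0$ as $k'\to\infty$. For the remaining classes each level converges weakly to $\mu_0$. This measure does not charge the lines through junctions, nor the limits of the curves $\theta=\theta_k$.

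\section{Propagation of the mass}

\begin{prop}\label{p:fio}
Let $D$ be a branch whose step is not a rescaling. Let $f_1,f_2$ be its initial and final levels, cut off microlocally near $D$ and $F(D)$. There is a unitary Fourier integral operator $U$ quantizing the step, with parameter $\hbar\le Ch^{1/4}$, such that
\[
\|T(f_2-Uf_1)\|_{L^2(F(D_t))}=O(t^{-\infty})\,n_D+O(h^c),\qquad D_t=\{z\in D:\ d\ge t,\ w^A\le t\}.
\]
Here $\|f_1\|,\|f_2\|\le n_D$ and $\sum_Dn_D^2\le C$. The symbol bounds for $U$ are uniform in $k$, and each derivative costs a fixed power of $w$.
\end{prop}
\begin{proof}
The bound on $\sum n_D^2$ is the almost orthogonality just mentioned. For flights and twists, $U$ is the multiplier $e^{iL\mathsf C/h}$ or $e^{i\pi\nu_j}$, with $\hbar=h$ or $\hbar=h\theta_k^{-2}$, and the whole error is negligible.

For the other steps we show that $f_2-Uf_1$ is, up to a negligible error, a sum of boundedly many terms $Vg$. In each of them $V$ is a Fourier integral operator and $g$ is bounded in $L^2$ by $n_D$ times a power of $w$. Moreover $g$ vanishes on the side of the junction which corresponds to $D$, up to one unit from the junction. The estimate then follows from \eqref{packet}.

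We write free waves as
\[
v_G(q)=(2\pi h)^{-1/2}\int e^{iq\cdot(\cos\alpha,\sin\alpha)/h}G(\alpha)\,d\alpha .
\]
The phase space of $G$ is the space of lines $(\alpha,p)$. The trace of $v_G$ on the axis of the mouth is obtained from $G$ by the unitary change of variable $\eta=\sin\alpha$ and the Fourier transform. In this way we may regard traces as functions of $\alpha$.

\emph{Ordinary passages.} By the Jacobi--Anger expansion and $2J_\nu=H_\nu^{(1)}+H_\nu^{(2)}$, the restriction of $v_G$ to the unit circle is $\Gamma_+G+\Gamma_-G$. Here $\Gamma_\pm$ are elliptic Fourier multipliers, which send a line to the end and to the beginning of its chord. Let $\psi$ equal $h\partial_nu$ on the arc and $0$ on the rest of the circle. Put $\Psi=\Gamma_+^*\psi$ and $\mathsf S=-\Gamma_-^*(\Gamma_+^*)^{-1}$. Then $\mathsf S$ is a unimodular multiplier quantizing one reflection.

Apply Green's formula in the cap to $u$ and $v_G$, choosing $G$ so that $v_G$ is $O(h^\infty)$ on the axis within one unit of the junctions. After multiplying $\psi$ by a fixed constant, we find
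\[
\Psi-\mathsf S\Psi=\begin{cases}f_1&\text{on lines entering through the open mouth,}\\ 0&\text{on lines missing the closed mouth,}\\ -f_2&\text{on lines leaving through the open mouth.}\end{cases}
\]
Moreover $\Psi$ vanishes on chords which end off the arc, and $\mathsf S\Psi$ on chords which begin off it. Each of these five statements holds modulo a term $Vg$ as above. Combining them along the $n+1$ chords of the passage gives the claim with $U=\mathsf S^n$.

\emph{Gates.} It is enough to treat the entry gate. Test the trace against functions which are microlocalized near class $k$ and supported at least one unit inside the mouth. This unit is $2^{-k}h^{1/2}\ge h^{5/8}$, so functions of $Q$ act on such test functions as if there were no boundary. We may therefore replace the Cauchy data of $u$ by those of its expansion in the modes $\Phi_j$. The entering part of this expansion is
\[
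\sum c_j(0)(h\nu_j)^{-1/2}\Phi_j(r)e^{i\nu_j\vartheta},
\]
which is a free wave across $r=1$. By Schl\"afli's integral for $J_\nu$ and the formula for the norms, it equals $v_G$ with
\[
G(\alpha)=\sum|2\Theta'(\nu_j)|^{-1/2}c_j(0)e^{i\nu_j\alpha}.
\]
So the trace of $u$ and that of $v_G$ agree up to one unit from the junction. Now $G$ is obtained from the mode function by the unitary change of frequency variable $j\mapsto\nu_j$. Put $\hbar=h\theta_k^{-3}$, and divide $1-|y|$, $\eta$ and $j$ by $\theta_k^2$, $\theta_k$ and $\hbar^{-1}$. By Debye's expansion, the map from the mode function to the trace of $v_G$ is then a Fourier integral operator with parameter $\hbar$ and uniformly smooth data. Its inverse is $U$.
\end{proof}

We now replace $u$ by a random trajectory, which we call \emph{the chain}. Its law $\PP$ is a finite measure and is not normalized.

\begin{prop}\label{p:chain}
There is a stationary sequence $(\rho_n,\kappa_n)_{n\in\mathbb Z}$ in $X\times[0,\infty]$ such that $\rho_n$ has law $\mu_h$ and the following hold.
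\begin{enumerate}
\item[(a)] If $\kappa_n<\infty$, then $\rho_{n+1}$ lies in the image of the branch containing $\rho_n$, at Euclidean distance $\kappa_n$ from $F\rho_n$. Also $|\theta/\theta_k-1|>h^{1/30}$ at both points, for all $k$.
\item[(b)] $\PP(\rho_0\text{ is a checkpoint other than the end of the core},\ d\ge t,\ w^A\le t,\ \kappa_0>t)$ is $O(t^{-\infty})+O(h^c)$.
\item[(c)] Let $S$ be a set of states whose next step is a rescaling, and let $S_B$ be the $2B$-neighbourhood of $S\cup FS$. Then
\[
\PP(\rho_0\in S,\ \kappa_0>t)\le\sum_{B\ge t}O(B^{-\infty})\mu_h(S_B)+O(h^c).
\]
Moreover it is negligibly rare that $\rho_1$ is the image of a rescaling and $\kappa_0=\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
For each branch $D$ apply Proposition \ref{p:couple} to $Tf_1$ and $TUf_1$. For a rescaling, $U$ is a dilation and $Uf_1=f_2$. Restrict the resulting measure to $D\times F(D)$, multiply it by $\min(1,|Tf_2|^2/|TUf_1|^2)$, and remove the pairs excluded in (a). Up to a negligible correction, the sum over all branches has both marginals at most $\mu_h$. The two deficits have the same mass. Couple them arbitrarily, and put $\kappa=\infty$ for these transitions. We obtain a measure on $X\times X$ with both marginals equal to $\mu_h$, hence a stationary Markov chain.

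The density of each coupling is at most $O(\langle z'-Fz\rangle^{-\infty})\big(|Tf_1(z)|^2+|TUf_1(z')|^2\big)$, with distances distorted by at most a power of $w$. Together with Proposition \ref{p:fio} this gives (b). It also gives (c). Indeed, the branch of a rescaling is bounded only by curves $\theta=\theta_k$, on levels where these are at least $ch^{-1/8}$ units apart. So a pair which is not kept is either excluded in (a) or has $|z'-Fz|\ge h^{-c}$.
\end{proof}

All our constructions are symmetric under time reversal, and we use them in both directions.

\section{Tubes around a trajectory}

Fix a small $\eps_0>0$ and a small $c_1>0$. For $z\in X$ and $R\le h^{-c_1}$, the \emph{$R$-tube} of $z$ is the sequence of balls with centres $z_j$ and radii $r_j=R\Lambda_j$. Its \emph{size} at index $j$ is $h^{1/2}r_j$. The tube \emph{passes} the index $n$ if
\begin{equation}\label{pass}
\sum_{j\le n,\ z_j\text{ a checkpoint}}r_j/d(z_j)<\eps_0 .
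\end{equation}
It \emph{reaches} all indices up to and including the first checkpoint that it does not pass. There is one exception: if that checkpoint ends a run (1), the tube reaches only the first of its states on this run.

A tube which enters a passage of class $k$ with size $s$ passes the entry gate only if $s\le C16^{-k}$, and the twist only if $s\le C64^{-k}$. The whole passage expands by $C16^k$. Hence:
\begin{equation}\label{size}
\parbox{0.85\textwidth}{after a flight passed with size $s$, the size is $O(s^{c})$ at all indices reached up to the next flight.}
\end{equation}
In the same way, for fixed $R$ the size is negligible up to the first flight.

We say that the chain \emph{follows} the tube from index $N$ to index $n$ if the following holds after a shift of its time. The tube reaches $n$, we have $|\rho_N-z_N|\le r_N$ and $r_N\ge1$, and
\[
\kappa_j\le r_j^{1/2},\qquad w(z_j)^A\le r_j^{1/4}\qquad(N\le j<n).
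\]
When $N=0$ and $\rho_0=z$ we call this time a \emph{start}.

\begin{prop}\label{p:shadow}
\textup{(a)} A chain which follows a tube makes the same steps as $z_j$, and $|\rho_j-z_j|\le Cr_j$. The same holds for a true orbit which begins in one of the balls. Along either sequence $w$, $d$ (at the checkpoints passed) and the norms of products of derivatives of $F$ are comparable to those along $z_j$.

\textup{(b)} Suppose that the chain enters several tubes at distinct times and follows all of them up to a common time. Consider those tubes whose radius grows, between the entrance and that time, by a factor in $[a,a']$. Then the states at which they are entered have total weight at most $\log_2(a'/a)+C$, and there are at most $C\log(2a'/a)$ of them.
\end{prop}
\begin{proof}
Let $E_j=\rho_j-z_j$. By \eqref{second} and Proposition \ref{p:hyp},
\[
|E_n|\le Cr_n\Big(1+\sum_{j\text{ checkpoint}}\frac{|E_j|^2}{r_jd(z_j)}+\sum_j r_j^{-1/4}\Big),
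\]
as long as the steps agree. The last sum is bounded, since $r_j$ grows exponentially. By \eqref{pass} and induction, $|E_j|\le Cr_j$ if $\eps_0$ is small.

The steps do agree. At checkpoints this follows from the definition of $d$. On a run (1), the ratio of the width of the tube to the distance from the curves $\theta=\theta_k$ is the same as at the end of the run. On a run (4), each level is a single branch. Between the gates the errors $\kappa_j$ change $\theta$ by a relative amount $O(h^{1/20})$, so the class cannot change, by Proposition \ref{p:chain}(a). For true orbits which begin between the gates, we discard once and for all the negligible set of $z$ with $|\theta/\theta_k-1|\le h^{1/30}$.

Expanding the product of the derivatives at $\rho_j,\dots,\rho_{n-1}$ around those at $z_j,\dots,z_{n-1}$, we see that the two products differ by $O(\eps_0\Lambda_n/\Lambda_j)$. This proves (a).

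For (b), the growth factor of each tube is comparable to the norm of the product of derivatives along the chain. So it is comparable to the growth of the earliest tube over the same interval of time. Apply Proposition \ref{p:hyp} to that tube.
\end{proof}

We use part (b) together with stationarity. To bound the measure of the starts at which something happens later, we fix the later time and count the starts. For example, let $E$ be a set of checkpoints. Define the \emph{score in $E$} of a chain following a tube to be
\[
\sum_j1_E(\rho_j)\min\Big(1,\ \frac{r_j}{d(\rho_j)},\ \frac{w(\rho_j)^Ad(\rho_j)}{r_j}\Big).
\]
For fixed $R$, a given time receives a bounded number of starts from each dyadic range of $r_j$. Hence the integral of the score over all starts is at most
\begin{equation}\label{score}
C\int_E\log(2w)\,d\mu_h .
\end{equation}
By (M1) this is bounded, and it tends to $0$ with $\mu_h(E)$.

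Some tubes will give us no gap. We say that $z$ is \emph{wrapped}, and write $z\in\cW^+(R)$, if its $R$-tube passes the end of the core, or reaches a twist $z_n$ with $\Lambda_n\ge R\,d(z_n)$. In the second case the tube winds many times around the circle. Define $\cW^-(R)$ in the same way with time reversed. These sets decrease as $R$ grows. Put
\[
\cN(R)=X\setminus\big(\cW^+(R)\cup\cW^-(R)\big),\qquad\fm(R)=\mu_h(\cN(R)),
\]
and $\cN(R)=X$ for $R>h^{-c_1}$. The measure $\mu_h(X)$ may be much larger than $\fm(R)$, so our errors have to be bounded in terms of $\fm$.

Let $z\in\cN(R)$ and $B\ge R$. Let $z'$ be a state on the same run, at most $\log_2B$ levels away, whose line is within distance $B$ of that of $z$. If $z'\in\cW^\pm(B^C)$, then the $R$-tube of $z$ lies well inside the $B^C$-tube of $z'$, and Proposition \ref{p:shadow}(a) gives $z\in\cW^\pm(R)$. So $z'\in\cN(B^C)$. A chain which has left its first run after $O(\log B)$ steps is within $O(\log B)$ steps of an end of a run. Using (M1), we conclude:
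\begin{equation}\label{local}
\parbox{0.85\textwidth}{the states within distance $B$ of the balls of radius at most $B$ in the $R$-tubes of points of $\cN(R)$ lie in a set of measure at most $\fm(B^C)+C\log B$.}
\end{equation}

\begin{prop}\label{p:follow}
Among the starts $z\in\cN(2R)$, consider those for which the chain does not follow the $R$-tube as far as it reaches, or for which $w(z_j)^{2A}>r_j^{1/4}$ at some index reached. They have measure at most
\[
\cE(R)=CR^{-c}+C\sum_{B\ge R}\fm(B)/B+O(h^c).
\]
\end{prop}
\begin{proof}
Look at the first index $j$ at which one of the conditions fails, and let $r_j\asymp B\ge R$. A given time of the chain receives a bounded number of starts for each $B$, and only $O(\log(1/h))$ values of $B$ occur. If the condition on $w$ fails, then $w(\rho_j)\ge cB^c$, which has measure $O(B^{-c})$ by (M1). If the condition on $\kappa_j$ fails at a checkpoint, use Proposition \ref{p:chain}(b). If it fails at a rescaling, use Proposition \ref{p:chain}(c) and \eqref{local}. In these two cases we get
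\begin{equation}\label{noise}
\sum_{B'\ge B^c}O(B'^{-\infty})\big(1+\fm(B')\big)+O(h^c).
\end{equation}
Since $\fm$ is increasing, we may restrict this sum to $B'\ge B$. Now sum over $B$.
\end{proof}

\begin{prop}\label{p:balance}
Suppose that $\mu_0\ne0$. If $R_0$ is large and fixed, then for small $h$,
\[
\fm(R_0)\ge c,\qquad \fm(R)\le C\,\fm(R_0)\log R\quad(R\ge R_0).
\]
\end{prop}
\begin{proof}
Suppose that $z\in\cW^\pm(R)\cap\cN(2R)$ and that the chain follows the $R$-tube. There are two ways in which the $2R$-tube can fail to be wrapped. Either the sum \eqref{pass} for the $R$-tube is at least $\eps_0/2$, so that the score is at least $c$, or $\Lambda_n/d(z_n)\in[R,2R]$ at the twist. By \eqref{score} and Proposition \ref{p:shadow}(b), both have bounded measure. Therefore
\[
\fm(2R)\le\fm(R)+C+2\cE(R).
\]
Let $M=\sup_{R\ge R_0}\fm(R)/\log R$, which is finite for each $h$. Summing over $R$ gives $M\le C+\fm(R_0)+CR_0^{-1/2}M$, where (M1) covers the range $R>h^{-c_1}$. Hence
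\begin{equation}\label{growth}
\fm(R)\le C\big(1+\fm(R_0)\big)\log R ,\qquad \cE(R)\le CR^{-c}\big(1+\fm(R_0)\big)+O(h^c).
\end{equation}

It remains to bound $\fm(R_0)$ from below. Say that a start is \emph{lost forward} if, for some $R\ge R_0$, it belongs to $\cW^+(R)$ and the chain follows the $R$-tube to the twist, or to the end of the core, in question.

Fix a time at which the chain is at a twist of class $k$, so that $d\asymp16^{-k}h^{-1/2}\ge c$. A start which is lost there has growth factor at least $R_0d$. If the start comes after the entry gate, its growth factor is at most $C2^k$. Otherwise its tube has passed the gate, where $d\le C8^{-k}h^{-1/2}$, and its growth factor at the twist is at most $C4^kd/R_0$. This second bound exceeds the first. By Proposition \ref{p:shadow}(b), if $R_0$ is large, the lost starts have total weight at most
\[
\begin{cases}k&\text{if all of them come after the gate,}\\ 2k-C_0&\text{otherwise.}\end{cases}
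\]
At the end of the core the growth factors lie between $c$ and $C2^{k_1}/R_0$, and the total weight is at most $k_1-C_0$.

Now look back along the chain from the same time. By Proposition \ref{p:chain}(c), outside a negligible set, a chain at a twist has just gone through the $k+1$ states of a run (2), all of weight one. If it came through the gate, it has also gone through $k+1-C_0$ states of weight one on a run (1). The same holds for the core, with $k=k_1$. So, by stationarity, the integral of $\omega$ over the starts lost forward is at most the measure of the states of weight one on the runs (1) and (2), plus $o(1)$.

In the same way, the starts lost backward are paid for by the runs (3) and (4). The states with $i=0$ have not been used. Since $\omega\le1$, the starts which are lost in neither direction have measure at least $c_0\mu_h(\{i=0\})-o(1)$. This is bounded below independently of $R_0$.

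Such a start either lies in $\cN(R_0)$, or lies in $\cN(2R)\setminus\cN(R)$ for some $R\ge R_0$ and one of its $R$-tubes is not followed. By Proposition \ref{p:follow} and \eqref{growth},
\[
c\le\fm(R_0)+2\sum_{R\ge R_0}\cE(R)\le\fm(R_0)+CR_0^{-c}\big(1+\fm(R_0)\big)+o(1).
\]
The proposition follows for large $R_0$.
\end{proof}

\section{Semiclassical measures in the stadium}

In this section we assume (H), that $\mu_0\ne0$, and that $\supp\mu$ is not the whole phase space. We will reach a contradiction.

Fix $R_0$ as in Proposition \ref{p:balance}, and write $\cN=\cN(R_0)$, $\fm=\fm(R_0)$. \emph{Probability} now refers to the measure $\fm^{-1}\mu_h$ on $\cN$. Since $\fm\ge c$, a set of measure $o(1)$ has probability $o(1)$. By (M2) we may therefore discard the states within any fixed number of steps of a checkpoint with $d\le h^{-1/4}$, and we do so without further mention.

Let $s(z,R)$ be the largest size with which the $R$-tube of $z$ passes a flight, or $0$ if it passes none.

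\begin{prop}\label{p:scales}
For every $\eps>0$ there is $\delta>0$ with the following property. For each large $R_1$ there are $R_2$ and $\delta_h\to0$ such that, for small $h$, with probability at least $1-\eps$, some $R\in[R_1,R_2]$ satisfies
\[
s(z,R)\ge\delta\quad\text{or}\quad s(z,R)\le\delta_h,
\]
and $w(z_j)^{2A}\le r_j^{1/4}$ at all indices reached by the $R$-tube.
\end{prop}
\begin{proof}
We allow errors $O(\eps)$ in the probabilities. Choose $R_*$ with $\sum_{R\ge R_*}\cE(R)\le\eps\fm$. Then we may assume that the condition on $w$ holds for all $R\ge R_*$, and that the chain follows the $R_*$-tube. Pass to a subsequence along which the law of $s(z,R_*)$ converges. We find $\delta>0$ and $\delta_h\to0$ such that $\delta_h<s(z,R_*)<\delta$ has probability at most $\eps$. If $s(z,R_*)\le\delta_h$, then $s(z,R_1)\le R_1\delta_h$, and we take $R=R_1$.

For the other case, call a time of the chain a \emph{landing} if, following the $R_*$-tube of some start, it is at a flight which that tube passes with size at least $\delta$. A landing belongs to at most $C(\delta)$ starts. Given $T_1<T_2$, consider the landings for which there is no landing between $T_1$ and $T_2$ flights earlier. Among $T_2$ consecutive flights there are at most $T_1$ of these, so they have measure $O(T_1/T_2)$. If $T_2$ is large, we may thus assume that the landing of $z$ is preceded by another one in this range.

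At the earlier landing, let $q$ be the ratio of the radius of its own tube to that of the tube of $z$. By Proposition \ref{p:hyp}, $q$ is large when $T_1$ is large. By \eqref{size}, $q\le C(\delta,T_2)$. As in the proof of Proposition \ref{p:shadow}(b), the larger tube therefore starts earlier, and the ratio of the radii is comparable to $q$ throughout. So, if $R$ is a small multiple of $qR_*$, the $R$-tube of $z$ passes all checkpoints up to that flight, and it has size at least $c\delta$ there. Choose $T_1$ so large that $R\ge R_1$.
\end{proof}

The next proposition finds, near $z$, a thin tube in which the chain is unlikely to be.

\begin{prop}\label{p:thin}
Given $\delta$, there is $\sigma>0$ with the following property. For $R_1,R_2$ as above there is a set of checkpoints $E_h$ with $\mu_h(E_h)\to0$ such that, for $z$ and $R$ as in Proposition \ref{p:scales}, some point $z'=z+tRe$, $|t|\le1$, satisfies the following. The $\sigma R$-tube of $z'$ reaches an index $n$ such that any chain following it from a bounded index up to $n$ has score at least $c(R_2)>0$ in $E_h$.
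\end{prop}
\begin{proof}
At each index reached, consider the curve $t\mapsto F^j(z+tRe)$. By Proposition \ref{p:shadow} and its proof, the derivative of this curve is $R\,DF^j(z)e+O(\eps_0r_j)$, and it is Lipschitz with constant $O(\eps_0r_j)$.

\emph{Case 1: $s(z,R)\ge\delta$.} At the flight in question, in the coordinates $(y,\eta)$, these curves form a family which is precompact in $C^1$. Its limits are $C^{1,1}$ curves which become strictly unstable after the flight.

Such a curve contains a point with a dense forward orbit. Indeed, the stadium is ergodic \cite{Bu}, its stable lamination is absolutely continuous, and by the growth lemma a fixed fraction of the points of any short unstable segment have stable manifolds of length comparable to the segment \cite[Chapter 8]{CM}. Apply this to a short chord of the curve. These stable manifolds cross the curve itself, and their union has positive area, so one of them contains a point with a dense orbit.

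Hence no limit curve lies in $\supp\mu_0$. By compactness, each of our curves has a point at distance at least $\delta'(\delta)>0$ from $\supp\mu_0$. Let $z'$ correspond to it, and take $\sigma$ much smaller than $\delta'$. Put into $E_h$ the flights at distance at least $\delta'/2$ from $\supp\mu_0$.

\emph{Case 2: $s(z,R)\le\delta_h$.} We may assume that $\delta_h$ tends to $0$ slowly. By \eqref{size}, the size is $O(\delta_h^c)$ at all indices reached. Put into $E_h$ the checkpoints with $h^{1/2}d\le\delta_h^{c'}$, where $c'$ is small. They have measure $o(1)$ by (M2). The checkpoints outside $E_h$ contribute $o(1)$ to the sum \eqref{pass}.

Since $z$ is not wrapped, the tube does not pass the end of the core, so there is a first checkpoint $z_n$ which it does not pass. If the earlier checkpoints contribute at least $\eps_0/2$ to \eqref{pass}, take $z'=z$. Otherwise $d(z_n)\le2r_n/\eps_0$, and there are three possibilities.

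If $z_n$ is a flight, take $z'=z$; here $w^Ad=h^{-1/2}\ge r_n$.

If $z_n$ is a twist, take $z'=z$ again. Since $z\notin\cW^+(R_0)$, we have $r_n\le RR_0\,d(z_n)$, so the score at the twist is at least $c(R_2)$.

In the remaining cases, look at the curve at the last index reached, where its length is comparable to the radius $r$. It is uniformly transversal to the curves used to define $d$, as we saw in Section \ref{s:stadium}. Since the preceding flight or twist was passed, only boundedly many of those curves come near it, apart from the lacunary family $\theta=\theta_k$. So it has a point at distance at least $cr$ from all of them. Let $z'$ correspond to this point. For small $\sigma$, the $\sigma R$-tube of $z'$ reaches the next checkpoint of $z'$. There, if $r'$ denotes the radius of the $R$-tube of $z'$, we have $d\le Cr'$ and $w^Ad\ge cr'$, and the same holds for a chain following the thin tube. This checkpoint lies in $E_h$ and gives a score of at least $c\sigma$.
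\end{proof}

We convert the thin tubes into exact gaps for $u$. Given a large $K$, let $N=N(z)$ be the first index with $\Lambda_N\ge K$, so that $N\le C\log K$. Let $\ell_z$ be a linear form of Euclidean norm one which vanishes on the direction most contracted by $DF^N(z)$. Let $O_z$ be a metaplectic rotation which carries the coordinate $x$ to $\ell_z$. We write $f$ for the level to which $z$ belongs.

\begin{prop}\label{p:gap}
For every $\eps>0$ there is $\sigma>0$ with the following property. For each large $R_1$ there is $R_2$ such that, for large $K$ and small $h$, we can find a set $Z\subset\cN$ of probability at least $1-\eps$ and, for $z\in Z$, a number $R\in[R_1,R_2]$ and an interval $I_z\subset[-R/\sigma,R/\sigma]$ of length $\sigma R$, so that for every $\phi\in C_c^\infty(\R)$
\[
\lim_{K\to\infty}\limsup_{h\to0}\ \frac1\fm\int_{\{z\in Z:\ \supp\phi\subset I_z\}}|\langle f,\tau_zO_z\phi\rangle|^2\,dz=0 .
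\]
\end{prop}
\begin{proof}
Let $Z$ consist of the points given by Proposition \ref{p:scales} with $w(z)\le w_0$, where $w_0=w_0(\eps)$ is large. There are finitely many values of $R$, and we treat each separately. Let $z'$ and $\sigma$ be as in Proposition \ref{p:thin}. Let $I_z$ be centred at $\ell_z(z'-z)$ and have length $\sigma'R$, where $\sigma'$ is small in terms of $\sigma$ and $w_0$. At the end we rename $\sigma'$ as $\sigma$.

Let $G_z$ be the ball of index $N(z)$ in the $\sigma R$-tube of $z'$, and let $G=\bigcup_zG_z$. We claim that
\begin{equation}\label{G}
\mu_h(G)\le O(K^{-\infty})\,\fm+o(1).
\end{equation}
Whenever $\rho_0\in G$, choose measurably a ball $G_z$ containing it, and try to follow that tube. Its radius at the entrance lies between $cK$ and $K^2$. So, by Proposition \ref{p:shadow}(b), a given time receives $O(\log K)$ entrances from each dyadic range of radii. The condition on $w$ holds for large $K$, by Proposition \ref{p:scales}. By \eqref{noise} and Proposition \ref{p:balance}, the condition on $\kappa$ fails on a set of measure $O(K^{-\infty})\fm+o(1)$. On the rest the score in $E_h$ is at least $c(R_2)$. By the proof of \eqref{score}, this has measure $o(1)$. This proves \eqref{G}.

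Now move the test function $N$ steps forward. A rescaling acts exactly by a dilation. At the checkpoints among the first $N$ steps we have $d\ge h^{-1/4}$, and $w$ is bounded in terms of $K$. So Proposition \ref{p:fio} and \eqref{packet} apply, and the states concerned have measure $O(\log K)$. Therefore
\[
|\langle f,\tau_zO_z\phi\rangle|=|\langle f_N,\tau_{z_N}\phi_z\rangle|+o_{L^2(dz)}(1),
\]
where $f_N$ is the level of $z_N$ and $\phi_z$ is the image of $O_z\phi$ under the metaplectic operator of $M=DF^N(z)$.

By the choice of $\ell_z$, the function $\phi_z$ is a rotated dilate of $\phi$ by the Euclidean norm of $M$, which lies between $K^{0.9}$ and $K^2$. Thus $T\phi_z(a)$ is $O(K^{-\infty}\langle a\rangle^{-\infty})$ at distance more than $K^{1/2}$ from the image under $M$ of the segment $\{v\perp\ker\ell_z:\ \ell_z(v)\in I_z\}$. Since $z'_N=z_N+M(z'-z)+o(1)$, this neighbourhood of the segment, translated to $z_N$, lies in $G_z$.

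The map $z\mapsto z_{N(z)}$ preserves area and is at most $C\log K$ to one. So \eqref{inv} and Schur's test bound the integral in the proposition by $K^C\mu_h(G)$ plus the contribution of the tails. By \eqref{local} and Proposition \ref{p:balance}, the tails contribute $O(K^{-\infty})\fm+o(1)$. Now use \eqref{G}.
\end{proof}

We can now prove the main result. In its statement no assumption is made on $\mu$.

\begin{thm}\label{t:main}
Let $\Omega$ be any stadium, and let $\mu$ be the semiclassical measure of a sequence of Dirichlet eigenfunctions, or more generally of a sequence satisfying \eqref{quasi}. Then at least one of the following holds:
\begin{enumerate}
\item $\supp\mu=\overline\Omega\times S^1$;
\item $\mu$ is carried by the vertical trajectories in $\Omega_0$;
\item $\mu$ gives positive mass to $\partial\Omega\times S^1$, or to a non-vertical periodic orbit through a junction.
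\end{enumerate}
\end{thm}
\begin{proof}
If all three fail, then the assumptions of this section hold. Choose $z\in\cN$ at random, and consider the random distribution
\[
v_z=\tau_z^{-1}f/Tf(z),\qquad |Tv_z(0)|=1 .
\]
By \eqref{local} and Proposition \ref{p:balance}, and by the trivial bound when $|a|\ge h^{-c}$, the expectation of $|Tv_z(a)|^2$ satisfies
\[
\frac1\fm\int_{\cN}|Tf(z+a)|^2\,dz\le C\langle a\rangle^{1/2}.
\]
So the expectation of $\int|Tv_z(a)|^2\langle a\rangle^{-3}da$ is bounded. The laws of $v_z$ are therefore tight in the space of tempered distributions with $\int|Tv(a)|^2\langle a\rangle^{-4}da<\infty$.

Apply Proposition \ref{p:gap} with $\eps=1/4$, for a sequence $R_1\to\infty$. Apply it also once with time reversed, which gives a form $\ell_z^-$ and an interval $I_z^-$. Let $K\to\infty$ slowly as $h\to0$. The kernel of $\ell_z^-$ is then asymptotically the image of an unstable vector from the past. By Proposition \ref{p:hyp}, the forward map expands this direction at the maximal rate, whereas it contracts $\ker\ell_z$. So the angle between the two kernels is bounded below in terms of $w(z)$.

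Pass to a subsequence along which $v_z$, the two forms, and all the intervals converge jointly in law. In the limit we obtain a random distribution $v\ne0$ and two independent linear forms. Dividing the integrand in Proposition \ref{p:gap} by $|Tf(z)|^2$ shows that $\langle v_z,O_z\phi\rangle\to0$ in probability on the event $\supp\phi\subset I_z$. So the limit $v$, written in the representation in which the relevant form is the position variable, vanishes on each limit interval.

With probability at least $3/4$, infinitely many of the forward intervals are present. With probability at least $3/4$, the backward interval is present. Take a sample for which both hold. After a metaplectic transformation, the two forms are $x$ and a multiple of $\zeta$. Proposition \ref{p:beurling} then gives $v=0$, a contradiction.
\end{proof}

\section{Applications}

We combine Theorem \ref{t:main} with the control estimate for a rectangle from \cite{BZ2}; see also \cite[Proposition 3.1]{Ma}. If $U\subset[0,L]$ is open and nonempty, then for all real $\lambda$ and all $v$ vanishing on $\partial\Omega_0$,
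\begin{equation}\label{rect}
\|v\|_{L^2(\Omega_0)}\le C\big(\|(\Delta+\lambda)v\|_{H^{-1}_xL^2_y}+\|v\|_{L^2(U\times[-1,1])}\big).
\end{equation}

\begin{thm}\label{t:control}
Let $\Omega$ be any stadium, and let $V$ be any neighbourhood of the four junctions in $\overline\Omega$. There is $C=C(L,V)$ such that, for all $\lambda\in\R$ and $u\in H^2\cap H^1_0(\Omega)$,
\begin{equation}\label{control}
\|u\|_{L^2(\Omega)}\le C\big(\|u\|_{L^2(V)}+\|(\Delta+\lambda)u\|_{L^2(\Omega)}\big).
\end{equation}
In particular, \eqref{intro} holds for all Dirichlet eigenfunctions.
\end{thm}
\begin{proof}
We may take $V$ open. If \eqref{control} fails, there is a normalized sequence for which the right-hand side tends to $0$. By positivity, compactness and unique continuation, $\lambda\to+\infty$. With $h=\lambda^{-1/2}$ the sequence satisfies \eqref{quasi}, and a subsequence has a semiclassical measure $\mu$ which vanishes over $V$.

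Alternative (1) of Theorem \ref{t:main} fails. Any orbit through a junction meets $V$, so it has no mass. The part of $\mu$ over $\partial\Omega$ is invariant under gliding along each of the four smooth pieces of the boundary \cite{BL}. These pieces end in $V$, so that part is zero too. Hence (3) fails, and $\mu$ is carried by the vertical trajectories in $\Omega_0$.

The vertical trajectories close to a mouth pass through $V$, so they have no mass either. Choose $\chi\in C_c^\infty((0,L))$ equal to $1$ near the projection of $\supp\mu$, and an open set $U\supset\supp\chi'$ whose closure avoids that projection. We have
\[
(\Delta+\lambda)(\chi u)=\chi(\Delta+\lambda)u+2\partial_x(\chi'u)-\chi''u .
\]
This tends to $0$ in $H^{-1}_xL^2_y$, and $u\to0$ in $L^2(U\times[-1,1])$. So \eqref{rect} gives $\|\chi u\|\to0$. But $\|\chi u\|\to1$, a contradiction.
\end{proof}

\begin{rem}
Let $\mathcal K\subset\overline\Omega$ be a compact set which contains no junction, for example the projection of finitely many unstable periodic orbits that avoid the junctions. Theorem \ref{t:control} gives $c>0$ such that every normalized eigenfunction has mass at least $c$ outside a fixed neighbourhood of $\mathcal K$. The weight of a scar on $\mathcal K$ is thus at most $1-c$. For eigenfunctions which are even or odd in both axes of the stadium, a neighbourhood of a single junction suffices in \eqref{intro}.
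\end{rem}

\begin{rem}
The estimate \eqref{control} is the resolvent condition which is equivalent to exact observability of the Schr\"odinger group in some finite time; see \cite[Theorem 4]{BZ1} and \cite{Mi}. Hence there are $T,C>0$ such that
\[
\|u_0\|^2_{L^2(\Omega)}\le C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(V)}\,dt .
\]
By duality, the Schr\"odinger equation in any stadium is exactly controllable from any neighbourhood of the junctions.
\end{rem}

\begin{rem}
The constants in Theorem \ref{t:control} come from compactness and are not effective. We expect that alternative (3) of Theorem \ref{t:main} can be omitted, but we have not proved this. Our argument needs (H) in order to obtain (M2), without which the gaps in Proposition \ref{p:gap} are not exact. In particular, we do not exclude whispering gallery modes.
\end{rem}

\begin{thebibliography}{HHM}
\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. 171 (2010).
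\end{thebibliography}

\end{document}
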